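\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\st}{\R^{1+N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}{\mathrm n}
\newcommand{\LV}{\mathcal{LV}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\sH}{\mathsf H}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rest}{\,\llcorner\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
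\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Lorentzian varifolds as limits of the hyperbolic\\ Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the structure of the singular limit of the hyperbolic
Ginzburg-Landau equation for all times, assuming only the natural bound on
the energy. For complex valued solutions, in every dimension, the limit
stress-energy tensor is the sum of the tensor of a free wave and of the
tensor of a stationary lorentzian varifold of codimension two. The set swept
out by the vortices is timelike, and the varifold contains it with its
integer multiplicity. For scalar solutions in one or two space dimensions
the limit is a stationary lorentzian varifold of codimension one. In higher
dimensions the scalar result holds up to a term of codimension two, whose
area is the positive part of the limit discrepancy. Examples show that the
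limits need not be weakly rectifiable.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Much work has been done on the limit as $\eps\to0^+$ of the hyperbolic
Ginzburg-Landau (HGL) equation
\begin{equation}\label{hgl}
\Box u=\frac{1}{\eps^2}\,W'(u),\qquad u:\st\to\R^k,\quad k\in\{1,2\},
\end{equation}
where the model potential is $W(u)=\frac14(1-|u|^2)^2$. This is the simplest
field equation describing relativistic domain walls ($k=1$) and strings
($k=2$). Its defects are expected to sweep out timelike minimal submanifolds
of Minkowski spacetime, of dimension $h=N+1-k$. A formal derivation for
$k=1$ is due to Neu \cite{Neu}, and a proof for $k=1,2$ was given by Jerrard
\cite{Je}; see \cite{dPJM} for finer asymptotics and \cite{CJ,GJ} for the
abelian Higgs model. These theorems start from a smooth solution of the
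limit problem, concern solutions which are initially very close to it, and
hold as long as it stays smooth. The last restriction is serious: for
instance, every closed string in the plane becomes singular in finite time
\cite{NT}.

For the parabolic counterpart of \eqref{hgl} none of these restrictions is
needed. By the theorems of Ilmanen \cite{Il} for $k=1$, and of Bethuel,
Orlandi and Smets \cite{BOS} for $k=2$ (see also \cite{AS}), a bound on the
initial energy gives convergence for all times to a varifold moving by mean
curvature. When $k=2$ this varifold is accompanied by a phase solving the
heat equation. The proofs rest on monotonicity formulas, maximum principles
and parabolic regularity, which are not available for \eqref{hgl}.

A hyperbolic version of these theorems was sought by Bellettini, Novaga and
Orlandi. In \cite{BNO1} they proved that the limit is a stationary
rectifiable varifold, under several assumptions on the limit itself. The
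energy must be absolutely continuous with respect to the lagrangian, the
latter must have positive and finite $h$-dimensional density, a certain
tensor must be spacelike and, if $k=1$, equipartition must hold. In
\cite{BNO2} they developed the theory of {\it lorentzian varifolds}, one of
whose declared purposes is to provide a class containing the limits of HGL.
As far as we know it has remained open whether the limits do belong to this
class. For general data the compactness of the defects is known \cite{BLNO},
but it does not provide a law of motion.

\smallskip
In this paper we answer this question for $k=2$ in all dimensions, and for
$k=1$ when $N\le2$. Take any sequence of solutions whose energy is
$O(\eps^{-1})$ if $k=1$, and $O(|\log\eps|)$ if $k=2$. Let $T_*$ be a weak
limit of the normalized stress-energy tensors. Given a lorentzian varifold
$V$, let $T_V$ be the measure obtained by integrating the projections onto
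its planes. Our main result (Theorem \ref{th:k2}) says that, {\it if $k=2$,
then on the whole of $\st$}
\begin{equation}\label{main}
T_*=T_\varphi+T_V,\qquad \Box\varphi=0,\qquad
V \text{ \it a stationary lorentzian $(N-1)$-varifold},
\end{equation}
where $T_\varphi$ is the stress-energy tensor of the limit phase $\varphi$.
Moreover {\it the rectifiable set swept out by the vortices is timelike, and
$V$ dominates $\pi$ times the integer varifold carried by this set}. The
limits of the lagrangian and of the potential energy are also identified.

For $k=1$ and $N\le2$ we prove that {\it $T_*=T_V$ for a stationary
lorentzian $N$-varifold $V$, which contains the limit interface} (Theorem
\ref{th:k1}). For $k=1$ and $N\ge3$ our result is less complete. We obtain
$T_*=T_V+T_{V'}$, where $V'$ is an $(N-1)$-varifold whose area is the
positive part of the limit discrepancy. Thus, of the assumptions in
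\cite{BNO1}, only one of the two inequalities forming equipartition is still
needed in order to get a stationary $N$-varifold. We do not know whether
this inequality always holds.

\smallskip
Since $T_*$ is divergence free, the issue is to show that its density is an
average of projections onto timelike $h$-planes and of their null limits.
This is false before passing to the limit. For instance, where $u$ is
stationary and far from the minima of $W$, the stress-energy tensor is a
multiple of the identity. In the parabolic theory one identifies the density
by blowing up the limit on the set where it concentrates. Here this cannot
suffice, because the energy is not dissipated and the limit may be diffuse.

We therefore examine the solution at all scales, for fixed $\eps$, by
applying the euclidean heat semigroup of $\st$ to its stress-energy tensor.
As the scale decreases, we discard the energy located where the smoothed
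tensor already has the required form. The conservation law prevents the
remaining energy from concentrating as fast as a defect of codimension $k$
does. Consequently the remaining energy sits where $u$ is close to the
minima of $W$ and \eqref{hgl} is essentially linear. There the lagrangian is
a null form, and what survives in the limit is the free phase together with
pressureless radiation. The latter turns out to be a lorentzian varifold of
every dimension.

The first half of this scheme adapts two recent ideas. The use of the heat
flow, with a weight dissipated on the favourable region, comes from the
proof of Bouchitt\'e's vanishing mass conjecture by Gennaioli and Rindler
\cite{GR}. The bound on the rate of concentration, obtained from Hamilton's
matrix inequality \cite{Ha} and an integration by parts, follows De
Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. Their theorems do not
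apply here, since the energy density need not tend to zero in measure and
need not concentrate on a rectifiable set. The new point is to dissipate the
weight {\it slowly}. The weight then satisfies a Carleson type estimate with
a small constant, and this allows us to run a div-curl argument \cite{Mu}
against it at all scales at once. All the estimates on the weight are proved
below.

\smallskip
The paper is organized as follows. In Section \ref{sec:not} we fix the
notation and recall the definition of lorentzian varifold. In Section
\ref{sec:hgl} we list the assumptions and extract the limit objects. Section
\ref{sec:cones} contains the linear algebra, in particular the description
of degenerate stress-energy tensors (Lemma \ref{lem:ker}). The weight is
constructed in Section \ref{sec:weight}. In Section \ref{sec:linear} we show
that the solution is asymptotically linear with respect to this weight.
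These results are combined in Section \ref{sec:structure}, where we prove
the structure Theorem \ref{th:structure} and study the limit on the defect
set. The two convergence theorems are deduced in Section \ref{sec:conv}. The
examples of Section \ref{sec:ex} show that $T_\varphi$ cannot be omitted in
\eqref{main}, and that $V$ need not be weakly rectifiable. The Appendix
(Section \ref{sec:app}) collects the known facts on jacobians and on
measurable selections that we use.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}\label{sec:not}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Points of $\st$ are written $z=(t,x)$, and $\{e_\alpha\}$, $\{e^\alpha\}$
are the canonical basis and its dual. Greek indices run from $0$ to $N$ and
are summed when repeated. We set $\eta=\diag(-1,1,\dots,1)$. The lorentzian
product of two vectors, or of two covectors, is $(\cdot,\cdot)$, and
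$b^\flat:=\eta b$. Orthogonality is lorentzian unless otherwise stated. A
dot and $|\cdot|$ denote the euclidean product and norm. The symbols $\nabla$
and $\Delta$ denote the {\it euclidean} gradient and laplacian with respect
to {\it all} the $N+1$ variables, while
$\Box:=\eta^{\alpha\beta}\partial_\alpha\partial_\beta$. For a $1$-form $a$,
a $(1,1)$-tensor $T$ and a symmetric bilinear form $S$ we set
\[
\dv a:=\eta^{\alpha\beta}\partial_\alpha a_\beta,\qquad
(\dv T)_\beta:=\partial_\alpha T^\alpha_\beta,\qquad
\tr_\eta S:=\eta^{\alpha\beta}S_{\alpha\beta}.
\]
We write $S\ge0$ if $S(b,b)\ge0$ for every vector $b$. Functions are
identified with measures by means of the Lebesgue measure. A vector valued
Radon measure {\it takes values} in a closed convex cone if its density with
respect to its total variation does.

\subsection{Lorentzian varifolds}
We recall some definitions from \cite{BNO2}. Let $1\le h\le N$, and let
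$\Pi$ be a timelike $h$-plane. If $\{\n_j\}$ is an orthonormal basis of
$\Pi^\perp$, the projection onto $\Pi$ is
$P_\Pi=\Id-\sum_j\n_j\otimes\n_j^\flat$. Let $B_h$ be the set of the
matrices $P_\Pi/(P_\Pi)^0_0$. Its closure $\overline{B_h}$ is compact, and
is obtained by adding the {\it null matrices} $-b\otimes b^\flat$, with $b$
null and $b^0=1$. We denote by $K_h$ the convex cone generated by
$\overline{B_h}$. It is closed and Lorentz invariant.

\begin{Definition}[{\bf Varifolds and their tensors}]
A lorentzian $h$-varifold, $V\in\LV_h$, is a positive Radon measure on
$\st\times\overline{B_h}$. Its tensor and its area are the measures on $\st$
given by
\[
T_V(F):=\int_{F\times\overline{B_h}}Q\,dV(z,Q),\qquad
\sigma_V:=\frac1h\tr T_V .
\]
We say that $V$ is stationary if $\dv T_V=0$.
\end{Definition}

This is the notion of stationarity of \cite{BNO2}. In the notation used
there, $(T_V)^0_0=\mu_V$ and $\sigma_V=\mu_{\widetilde V^0}$. By Lemma
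\ref{lem:sel}, a Radon measure is of the form $T_V$ with $V\in\LV_h$ if and
only if it takes values in $K_h$.

An $h$-rectifiable set $\Sigma$ is timelike if $T_z\Sigma$ is timelike for
$\cH^h$-almost every $z\in\Sigma$. Its lorentzian area is
$\sigma^h=\lambda_\Sigma\cH^h$, with
\begin{equation}\label{area}
\lambda_\Sigma=\big|\det\big(\nu_i(\n_j)\big)\big| .
\end{equation}
Here $\{\n_j\}$ is as above with $\Pi=T_z\Sigma$, and $\{\nu_i\}$ is a
euclidean orthonormal basis of the covectors vanishing on $\Pi$. Indeed, an
orthonormal basis $\{b_i\}$ of $\Pi$ spans a parallelepiped of unit
lorentzian area, and
$1=|\det(b_1,\dots,b_h,\n_1,\dots)|=|b_1\wedge\dots\wedge b_h|\,
|\det(\nu_i(\n_j))|$. Given a multiplicity $\Theta$, we denote by
$V(\Sigma,\Theta)$ the associated rectifiable varifold. Its tensor is
$\Theta\,P_{T_z\Sigma}\,\sigma^h\rest\Sigma$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
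\section{The hyperbolic Ginzburg-Landau equation}\label{sec:hgl}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
From now on $k\in\{1,2\}$, $N\ge k$ and $h:=N+1-k$. We assume that
$W\in C^1(\R^k)$ has the form $W(u)=W_0(|u|)$, where
\begin{equation}\label{pot}
W_0\in C^3((0,+\infty)),\qquad W_0(1)=0,\qquad
\inf_{\xi\ge0,\ \xi\neq1}\frac{W_0(\xi)}{(\xi-1)^2}>0 .
\end{equation}
We set $m:=\sqrt{W_0''(1)}>0$. The letter $C$ denotes constants depending
only on $N$ and $W$.

For a pair $X=(S,w)$, with $S$ a symmetric bilinear form and $w\in\R$, define
\[
\ell(X):=\tfrac12\tr_\eta S+w,\qquad
e(X):=\tfrac12\sum_\alpha S_{\alpha\alpha}+w,\qquad
T(X):=\ell(X)\,\Id-\eta^{-1}S .
\]
These maps are linear, and $T(X)^0_0=e(X)$. On the closed convex cone
\[
\cC:=\{(S,w):\ S\ge0,\ w\ge0\}
\]
we have $|X|\le C\,e(X)$. The cone $\cC$ and the maps $\ell$, $T$ do not
depend on the Lorentz frame.

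With a map $u=u_\eps$ we associate the $\cC$-valued field
\[
X=(S,w):=c\,\Big(\partial_\alpha u\cdot\partial_\beta u,\ \frac{W(u)}{\eps^2}\Big),
\qquad
c=c_\eps:=\begin{cases}\eps&\text{if }k=1,\\ 1/|\log\eps|&\text{if }k=2.\end{cases}
\]
Then $\ell=\ell(X)$, $e=e(X)$ and $T=T(X)$ are the normalized lagrangian,
energy density and stress-energy tensor of $u$. We usually omit the index
$\eps$, and we mark limits as $\eps\to0$ with a star.

\begin{Definition}[{\bf Solutions with bounded energy}]\label{def:sol}
A solution is a map $u\in H^1_\loc(\st;\R^k)$, with
$W(u),W'(u)\in L^1_\loc$, which satisfies \eqref{hgl} and $\dv T=0$ in the
sense of distributions. A sequence of solutions $u_\eps$, $\eps\to0^+$, has
bounded energy if
\begin{equation}\label{energy}
\sup_\eps\ \sup_{z\in\st}\ \int_{\{|z'-z|<1\}}e\,dz'<+\infty .
\end{equation}
\end{Definition}

For $C^2$ solutions the condition $\dv T=0$ follows from \eqref{hgl}, and
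\eqref{energy} holds as soon as $\int_{\R^N}e(0,x)\,dx$ is bounded uniformly
in $\eps$. See \cite{ShSt} for the existence of global solutions.

In the rest of the paper we fix a sequence of solutions with bounded energy.

\subsection{Massless and massive components}
Fix $g\in C^\infty_c((\frac12,\frac32);[0,1])$ equal to $1$ near $1$. If
$k=2$, let $j(u):=u^1du^2-u^2du^1$ and $\widetilde u:=u/\max\{1,|u|\}$. We
define
\[
f:=\sqrt c\,g(|u|)\,(|u|-1),\qquad
a:=\begin{cases}0&\text{if }k=1,\\
\sqrt c\,g(|u|)\,|u|^{-2}j(u)&\text{if }k=2,\end{cases}
\]
and
\[
Y:=\Big(a,\ df,\ \frac{mf}{\eps}\Big),\qquad
r:=\Box f-\frac{m^2}{\eps^2}f,\qquad
U:=\min\big\{\big||u|-1\big|,1\big\}.
\]
We also introduce the $\cC$-valued quadratic map
\[
B(Y_1,Y_2,Y_3):=\big(Y_1\otimes Y_1+Y_2\otimes Y_2,\ \tfrac12Y_3^2\big).
\]

\begin{Lemma}[{\bf Pointwise estimates}]\label{lem:point}
We have
\begin{gather}
|Y|^2\le Ce,\qquad |X-B(Y)|\le CUe,\qquad
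\eps^{-2}U^2+|\nabla U|^2\le Ce/c,\label{p1}\\
|r|+|da|+|\dv a|\le Ce/\sqrt c .\label{p2}
\end{gather}
If $k=2$, then also
\begin{equation}\label{p3}
\dv j(u)=0,\qquad
|a-\sqrt c\,j(u)|+|a-\sqrt c\,j(\widetilde u)|\le C\eps e/\sqrt c .
\end{equation}
\end{Lemma}
\begin{proof}
The first and third bounds in \eqref{p1} follow from \eqref{pot}. Where $U$
is small we have $S=df\otimes df+|u|^2a\otimes a$ and
$w-m^2f^2/(2\eps^2)=O(cU^3/\eps^2)$. Elsewhere $U$ is bounded below. This
gives the second bound.

For $F\in C^\infty_c(\R^k;\R^k)$ and $\psi\in C_c^\infty(\st)$ the map
$\psi F(u)$ belongs to $H^1\cap L^\infty$, so it can be used to test
\eqref{hgl}. Hence
\[
\dv\big(F(u)\cdot du\big)
=\eta^{\alpha\beta}\partial_\alpha\big(F(u)\big)\cdot\partial_\beta u
+\eps^{-2}F(u)\cdot W'(u).
\]
If $F$ is the gradient of $g(|u|)(|u|-1)$, then
$F(u)\cdot W'(u)-m^2g(|u|)(|u|-1)=O(U^2)$, and we obtain the bound on $r$.
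Let now $k=2$ and $u^\perp:=(-u^2,u^1)$, so that $u^\perp\cdot W'(u)=0$. The
choice $F=g(|u|)|u|^{-2}u^\perp$ gives the bound on $\dv a$. The bound on
$da$ holds because $a/\sqrt c$ is the pull-back through $u$ of a fixed smooth
form with compact support. Taking for $F$ the field $u^\perp$, cut off
radially at larger and larger distances, we get $\dv j(u)=0$. Finally, the
forms $a/\sqrt c$, $j(u)$ and $j(\widetilde u)$ differ from each other by at
most $C\big||u|-1\big|\,|\nabla u|\le C\eps e/c$.
\end{proof}

\subsection{The limit objects}
If $k=2$, then $|\partial_b\widetilde u|\le|\partial_bu|$ for every vector
$b$, and $(1-|\widetilde u|^2)^2\le CW(u)$. Thus Theorem \ref{th:jac} of the
Appendix applies to $\widetilde u$ in every ball.

\begin{Lemma}[{\bf Compactness}]\label{lem:comp}
Along a subsequence the following properties hold.
\begin{itemize}
\item[(i)] $X\rightharpoonup X_*=(S_*,w_*)$ as Radon measures, and
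$T_*:=T(X_*)$ is divergence free.
\item[(ii)] $Y\rightharpoonup(d\varphi,0,0)$ weakly in $L^2_\loc$, where
$\varphi\in H^1_\loc(\st)$ and $\Box\varphi=0$. If $k=1$ we take
$\varphi=0$.
\item[(iii)] If $k=1$, then $u\to u_*\in BV_\loc(\st;\{\pm1\})$ in
$L^1_\loc$. We denote by $\Sigma$ the jump set of $u_*$.
\item[(iv)] If $k=2$, then in the sense of distributions
\[
\sqrt c\,j(u)\to d\varphi,\qquad
\tfrac12dj(u)\to\pi\,\Theta\,\nu_1\wedge\nu_2\ \cH^h\rest\Sigma ,
\]
where $\Sigma$ is $h$-rectifiable, $\nu_1,\nu_2$ are euclidean orthonormal
conormals, and $\Theta\in L^1_\loc(\cH^h\rest\Sigma)$ has positive integer
values.
\end{itemize}
\end{Lemma}
\begin{proof}
Assertion (i) follows from \eqref{energy}, and (iii) is the usual
compactness theorem for phase transitions \cite{Mo}. By \eqref{p1}, $Y$ is
bounded in $L^2_\loc$. Hence $f\to0$ in $L^2_\loc$ and $df\rightharpoonup0$.
Moreover $m^2f/\eps=\eps\Box f-\eps r$ tends to zero in the sense of
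distributions, by \eqref{p2} and since $\eps/\sqrt c\to0$.

Let $k=2$. By \eqref{p3}, $j(u)-j(\widetilde u)\to0$ in $L^1_\loc$, so the
second limit in (iv) is given by Theorem \ref{th:jac}. In particular
$\sqrt c\,dj(u)\to0$. By \eqref{p3} again, $\sqrt c\,j(u)$ has the same
limit as $a$, and this limit is closed and divergence free.
\end{proof}

We keep this subsequence fixed, and we set $\ell_*:=\ell(X_*)$,
$e_*:=e(X_*)$ and
\[
X_\varphi:=(d\varphi\otimes d\varphi,0),\qquad T_\varphi:=T(X_\varphi).
\]
By mollifying $\varphi$ one checks that $\dv T_\varphi=0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The cones $\cR$ and $\cG_k$}\label{sec:cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section $X=(S,w)$ is a point of $\cC$, and $\ell=\ell(X)$.

\begin{Definition}[{\bf Radiation and planes}]
We set $\cR:=\{X\in\cC:\ \ell(X)=0\}$. With a timelike plane $\Pi$ of
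codimension $p\in\{1,2\}$ we associate
\[
X_\Pi:=\Big(\sum_{j=1}^p\n_j^\flat\otimes\n_j^\flat,\ 1-\frac p2\Big)\in\cC ,
\qquad\text{so that}\qquad \ell(X_\Pi)=1,\quad T(X_\Pi)=P_\Pi .
\]
We let $\cZ_k$ be the union of $\cR\cap\{e=1\}$ and of the set of all
$X_\Pi/e(X_\Pi)$ with $k\le p\le2$. We denote by $\cG_k$ the convex cone
generated by $\cZ_k$.
\end{Definition}

Along a sequence of planes, either $e(X_\Pi)$ stays bounded, and then so do
the normals, or $\ell(X_\Pi)/e(X_\Pi)\to0$ along a subsequence. Hence
$\cZ_k$ is compact and $\cG_k$ is closed.

\begin{Lemma}[{\bf Averages of rank one forms}]\label{lem:aver}
Every $S\ge0$ is a convex combination of forms $b^\flat\otimes b^\flat$ with
$(b,b)=\tr_\eta S$. If $S(\n,\n)=0$, all these vectors $b$ are orthogonal to
$\n$. Moreover:
\begin{itemize}
\item[(i)] if $\ell=2w>0$, then $X/\ell$ is a convex combination of elements
$X_\Pi$ with $\Pi$ of codimension one;
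\item[(ii)] $T(\cR)\subseteq K_1$, and $K_1\subseteq K_{h'}$ for
$1\le h'\le N$.
\end{itemize}
\end{Lemma}
\begin{proof}
Write $S=\sum_ib_i^\flat\otimes b_i^\flat$. This sum does not change if the
family $(b_i)$ is multiplied by an orthogonal matrix, so we may assume that
$(b_i,b_j)=0$ for $i\ne j$. Then $S$ is the average of
$b^\flat\otimes b^\flat$ over the vectors $b=\sum_i\pm b_i$, and each of
them satisfies $(b,b)=\tr_\eta S$. The number $S(\n,\n)$ is the average of
$(b,\n)^2$, which proves the second assertion.

In case (i) we have $\tr_\eta S=\ell$, and we take for $\Pi$ the planes
$b^\perp$. If $X\in\cR$, then $\tr_\eta S\le0$ and $T(X)$ is an average of
matrices $-b\otimes b^\flat$ with $(b,b)\le0$. These belong to $K_1$. The
last inclusion follows by Lorentz invariance from the identity
\[
h'\,P_{\R e_0}=P_{\mathrm{span}\{e_0,\dots,e_{h'-1}\}}
-\frac12\sum_{i=1}^{h'-1}\sum_\pm\,(e_0\pm e_i)\otimes(e_0\pm e_i)^\flat .
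\qedhere
\]
\end{proof}

\begin{Lemma}[{\bf Degenerate tensors}]\label{lem:ker}
Let $X\in\cC$, and let $\cN\subseteq\ker T(X)$ be a subspace of dimension
$k$. Then $X\in\cG_k$, and one of the following cases occurs:
\begin{itemize}
\item[(a)] $\ell=0$, and $S(\n,\cdot)=0$ for all $\n\in\cN$;
\item[(b)] $\ell>0$, the plane $\Pi:=\cN^\perp$ is timelike, and
$S=\ell\sum_{j=1}^k\n_j^\flat\otimes\n_j^\flat+S'$, where
\[
S'\ge0,\qquad S'(\n,\cdot)=0\ \text{ for }\n\in\cN,\qquad
\tr_\eta S'=(2-k)\ell-2w .
\]
\end{itemize}
\end{Lemma}
\begin{proof}
For $\n\in\cN$ we have $S(\n,\cdot)=\ell\,\n^\flat$. If $\ell=0$ we are in
case (a), and $X\in\cR$. Let $\ell\ne0$ and $\n\in\cN\setminus\{0\}$. Since
$S\ge0$ and $S(\n,\cdot)\ne0$, we have $\ell\,(\n,\n)=S(\n,\n)>0$. If
$\ell<0$, then $\n$ is timelike. In a frame where $\n$ is parallel to $e_0$
we find $e(X)=T(X)^0_0=0$, that is $X=0$, a contradiction. Hence $\ell>0$
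and $\cN$ is spacelike, and (b) holds with
$S':=S(P_\Pi\,\cdot,P_\Pi\,\cdot)$.

If $k=2$, then $X=\ell X_\Pi+(S',w)$ and $(S',w)\in\cR$. If $k=1$ and
$\ell\le2w$, then $X=\ell X_\Pi+(S',w-\ell/2)$, and again the last term is
in $\cR$. Finally, let $k=1$ and $\ell>2w$. By Lemma \ref{lem:aver},
$S'/(\ell-2w)$ is an average of forms $b^\flat\otimes b^\flat$ with
$b\in\Pi$ and $(b,b)=1$. Therefore $X$ is the corresponding average of
$2wX_\Pi+(\ell-2w)X_{\Pi\cap b^\perp}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Heat extensions and the weight $\omega$}\label{sec:weight}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $\Gamma_s(z):=(4\pi s)^{-(N+1)/2}\exp(-|z|^2/4s)$. For a function or a
measure $F$ on $\st$ we write $F_s:=\Gamma_s*F$. The variable $s>0$ is the
square of a scale, and is unrelated to the time $t$. If $F$ has uniformly
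bounded mass on unit balls, then $F_s$ and its derivatives are bounded for
$s$ away from $0$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{heat}
|\nabla^iF_s|^2\le Cs^{-i}\,(|F|^2)_s,\qquad i=0,1,2 .
\end{equation}
We set
\[
\rho:=1+e .
\]
The function $\rho_s(z)\exp(|z|^2/4s)$ is the Laplace transform of a
positive measure, hence it is log-convex. This gives Hamilton's inequality
\begin{equation}\label{ham}
\nabla^2\log\rho_s\ge-\frac{1}{2s}\,\Id .
\end{equation}

We now fix a linear functional $\Lambda$, of norm at most one, which is
nonnegative on $\cG_k$. We also fix $\delta\in(0,1)$ and a test function
\begin{equation}\label{zeta}
\zeta(z):=\exp\Big(-\sqrt{1+|z-z_0|^2/L^2}\,\Big),\qquad z_0\in\st,\ L>0 .
\end{equation}
Note that $|\nabla\log\zeta|\le1/L$. By \eqref{energy},
\[
E:=\sup_\eps\ \sup_{0<s\le1}\int\zeta\rho_s<+\infty .
\]
Single integrals are over $\st$, and double integrals are over
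$\st\times(0,s_0)$. Constants denoted by $C_\delta$ may depend on $N$, $W$,
$\Lambda$ and $\delta$. Finally we set
\[
\beta:=\frac14\ \text{ if }k=1,\qquad \beta:=\frac34\ \text{ if }k=2 .
\]
Near a defect of codimension $k$ one has $\rho_s\sim s^{-k/2}$. Since
$\beta<k/2$, estimate (v) below says that the weight does not see the
defects.

\begin{Proposition}[{\bf The weight}]\label{pro:weight}
There is $\kappa_0=\kappa_0(N)>0$ with the following property. For every
$\kappa\in(0,\kappa_0]$ there is $\theta\in(0,\frac1{20}]$ such that, for
all $0<s_0\le\min\{1,\kappa^2L^2\}$ and all $\eps$, there are smooth
functions $\omega>0$ and $q\ge0$ on $\st\times(0,s_0]$ satisfying
\begin{equation}\label{omega}
\partial_s\omega+\Delta\omega=q\,\omega,\qquad \omega(s_0)=\zeta ,
\end{equation}
and:
\begin{itemize}
\item[(i)] $\Lambda(X_s)\ge-\delta\rho_s$ and $|Y_s|^2\le\delta\rho_s$
wherever $q\neq0$;
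\item[(ii)] $|\nabla\omega|\le\omega/(50\sqrt s)$, and
$\omega(s)\le C\omega(s')$ for $s\le s'$;
\item[(iii)]
$\displaystyle\iint q\,\omega\rho_s+\iint\omega\,|\nabla Y_s|^2\le CE$;
\item[(iv)]
$\displaystyle\iint\rho_s\,\frac{|\nabla\omega|^2}{\omega}\le C_\delta\,\kappa^2E$;
\item[(v)]
$\displaystyle\int\omega(s)\,\rho_s^{1+\theta}\le
2\Big(\frac{s_0}{s}\Big)^{\beta\theta}\int\zeta\rho_{s_0}^{1+\theta}$
\ for all $s\in(0,s_0]$.
\end{itemize}
\end{Proposition}

\begin{proof}
Set
\[
A:=\frac{X_s}{\rho_s},\qquad y:=\frac{|Y_s|^2}{\rho_s},\qquad
v:=\nabla\log\rho_s,\qquad
D:=|\nabla A|^2+|\nabla y|^2+\frac{|\nabla Y_s|^2}{\rho_s}.
\]
Then $A\in\cC$ and $e(A)\le1$. By \eqref{p1} and \eqref{heat} there is
$C_1=C_1(N,W)$ such that $|A|^2+y^2+y\le C_1$.

\smallskip
{\it Step 1. Construction of $\omega$.} Choose a smooth function
$\chi=\chi(A,y)$ with values in $[0,1]$, such that
\[
\chi=1\ \text{ if }\Lambda(A)\ge-\delta/2\text{ and }y\le\delta/2,\qquad
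\chi=0\ \text{ if }\Lambda(A)\le-\delta\text{ or }y\ge\delta .
\]
Define $q:=\kappa\chi(A,y)/s$. Then (i) holds, and
$s|\nabla q|\le C_\delta\kappa\sqrt D$. We look for $\omega=\exp\psi$, where
\begin{equation}\label{psi}
\psi(s)=\Gamma_{s_0-s}*\log\zeta
+\int_s^{s_0}\Gamma_{s'-s}*\big(|\nabla\psi|^2-q\big)(s')\,ds' .
\end{equation}
Taking the gradient we get a fixed point equation $p=\mathcal F(p)$ for
$p=\nabla\psi$, which we consider with the norm
$\|p\|:=\sup_s\sqrt s\,\|p(s)\|_\infty$. We have
$\|\nabla\Gamma_s\|_{L^1}\le Cs^{-1/2}$, $\sqrt{s_0}/L\le\kappa$ and
$\int_s^\infty(s'-s)^{-1/2}\,ds'/s'=\pi/\sqrt s$. Therefore, with
$C_2=C_2(N)\ge1$,
\[
\|\mathcal F(p)\|\le C_2\big(\kappa+\|p\|^2\big),\qquad
\|\mathcal F(p)-\mathcal F(p')\|\le C_2\big(\|p\|+\|p'\|\big)\|p-p'\| .
\]
For $\kappa_0$ small, $\mathcal F$ is a contraction of the ball of radius
$2C_2\kappa$, and this radius is at most $1/50$. We obtain a solution of
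\eqref{psi}, hence of \eqref{omega}, satisfying the first bound in (ii). By
the maximum principle $\omega(s)\le\Gamma_{s'-s}*\omega(s')$. Since
$\log\omega(s')$ is Lipschitz with constant $1/\sqrt{s'}$, the second bound
in (ii) follows. In particular $\omega\le C\zeta$.

By parabolic regularity, the derivatives of $\psi$ are bounded for $s$ away
from $0$. So $\omega$ and its derivatives decay exponentially in $z$, which
justifies all the integrations by parts below. In particular, setting
$\sH:=\Delta-\partial_s$, for every smooth $\Phi$ which is bounded with its
derivatives for $s$ away from $0$ we have
\begin{equation}\label{basic}
\frac{d}{ds}\int\omega\,\Phi=\int\omega\,\big(q\,\Phi-\sH\Phi\big).
\end{equation}

\smallskip
{\it Step 2. Proof of (iii).} Let $\sH_v:=\sH+2v\cdot\nabla$, so that
$\sH(\rho_sF)=\rho_s\sH_vF$ for every function $F$. Since $\sH X_s=0$ and
$\sH|Y_s|^2=2|\nabla Y_s|^2$, we have $\sH_vA=0$ and
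$\sH_vy=2|\nabla Y_s|^2/\rho_s$. Hence the function
\[
G:=2C_1-|A|^2-y^2-y
\]
satisfies
\begin{equation}\label{G}
C_1\le G\le2C_1,\qquad \sH_vG\le-2D,\qquad |\nabla G|\le C\sqrt D .
\end{equation}
Integrating \eqref{basic} in $s$, with $\Phi=\rho_s$ and with
$\Phi=\rho_sG$, we find
\begin{equation}\label{budget}
\iint q\,\omega\rho_s\le E,\qquad \iint\omega\rho_sD\le C_1E .
\end{equation}
This contains (iii).

\smallskip
{\it Step 3. Proof of (iv).} From
$\partial_s\psi+\Delta\psi+|\nabla\psi|^2=q$ we compute
\[
(\partial_s+\Delta)\big(\omega|\nabla\psi|^2\big)
=\omega\big(q|\nabla\psi|^2+2|\nabla^2\psi|^2+2\nabla q\cdot\nabla\psi\big)
\ge-2\omega\,|\nabla q|\,|\nabla\psi| .
\]
Thus $Q(s):=\int\rho_s\,\omega|\nabla\psi|^2$ satisfies
\[
(sQ)'\ge Q-2s\int\rho_s\,\omega\,|\nabla q|\,|\nabla\psi|
\ge\frac Q2-2s^2\int\rho_s\,\omega\,|\nabla q|^2 .
\]
Integrating and using \eqref{budget} we get
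\[
\int_0^{s_0}Q\,ds\le2s_0Q(s_0)+C_\delta\kappa^2\iint\omega\rho_sD
\le C_\delta\kappa^2E .
\]

\smallskip
{\it Step 4. Use of the conservation law.} We claim that there is a smooth
function $M=M(A,y)$, with values in the symmetric matrices and depending
only on $N$, $\Lambda$, $\delta$, such that $0\le M\le\Id$ and
\begin{equation}\label{M}
|v|^2\le Mv\cdot v+C_\delta D,\qquad
\tr M\le k-1+\tfrac18+(N+1)\chi .
\end{equation}
Let $\mathsf T$ be the transpose of $T(A)$. From
$\dv\big(\rho_sT(A)\big)=0$ we get $|\mathsf Tv|\le C|\nabla A|$. From
$\nabla y=2Y_s\cdot\nabla Y_s/\rho_s-yv$ we get $y|v|\le C\sqrt D$.

The set $\{A\in\cC:\ e(A)\le1,\ \Lambda(A)\le-\delta/2\}$ is compact and
disjoint from $\cG_k$. By Lemma \ref{lem:ker}, on this set
$\dim\ker\mathsf T\le k-1$. So there is $\lambda_0>0$ such that, on this
set, at most $k-1$ singular values of $\mathsf T$ are smaller than
$\lambda_0$. Let $\gamma:=\lambda_0^2/(8N+8)$. Let $\chi_1(y)\in[0,1]$ be
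smooth, equal to $1$ for $y\le\delta/4$ and to $0$ for $y\ge\delta/2$.
Define
\[
M:=\chi_1(y)\,\gamma\,\big(\gamma\,\Id+\mathsf T^t\mathsf T\big)^{-1}.
\]
If $y\le\delta/4$, then $|v|^2-Mv\cdot v\le|\mathsf Tv|^2/\gamma$. If
$y>\delta/4$, then $|v|^2\le CD/\delta^2$. This proves the first inequality
in \eqref{M}. As for the second, if $y\ge\delta/2$ then $M=0$. If
$y<\delta/2$ and $\Lambda(A)\ge-\delta/2$, then $\chi=1$. In the remaining
case $\tr M\le k-1+(N+1)\gamma/\lambda_0^2$.

\smallskip
{\it Step 5. Proof of (v).} Let $\theta\le1/20$ and
$\Phi:=\rho_s^{1+\theta}G$. By \eqref{G} and Young's inequality,
\begin{equation}\label{HPhi}
\begin{aligned}
\sH\Phi&=\rho_s^{1+\theta}\Big(\theta(1+\theta)G|v|^2+\sH_vG
+2\theta\,v\cdot\nabla G\Big)\\
&\le\Phi\,\Big(\tfrac{11}{10}\,\theta|v|^2+\big(C\theta-C_1^{-1}\big)D\Big).
\end{aligned}
\end{equation}
The euclidean divergence of the field $\omega\Phi Mv$ has zero integral, and
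equals
\[
\omega\Phi\,\Big(\tr(M\nabla v)+(\nabla\cdot M)\cdot v
+Mv\cdot\Big((1+\theta)v+\frac{\nabla G}{G}+\frac{\nabla\omega}{\omega}\Big)\Big).
\]
Using \eqref{ham}, (ii) and $|\nabla M|+|\nabla G|\le C_\delta\sqrt D$, we
deduce
\begin{align*}
\int\omega\Phi\,Mv\cdot v
&\le\int\omega\Phi\,\Big(\frac{\tr M}{2s}+C_\delta|v|\sqrt D
+\frac{|v|}{50\sqrt s}\Big)\\
&\le\int\omega\Phi\,\Big(\frac{\tr M}{2s}+\frac1{100\,s}
+\frac{|v|^2}{50}+C_\delta D\Big).
\end{align*}
We combine this with \eqref{M} and absorb the term $|v|^2/50$. Since
$\frac{11}{10}\cdot\frac{50}{49}\big(\frac{k-1}2+\frac1{16}+\frac1{100}\big)
<\beta$ for $k=1,2$, we obtain
\[
\frac{11}{10}\int\omega\Phi\,|v|^2
\le\int\omega\Phi\,\Big(\frac\beta s+\frac{(N+1)\chi}{s}+C_\delta D\Big).
\]
By \eqref{basic} and \eqref{HPhi}, the function $I(s):=\int\omega\Phi$
satisfies
\[
-I'\le\int\omega\Phi\,\Big(\frac{\beta\theta}{s}
+\big((N+1)\theta-\kappa\big)\frac\chi s
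+\big(C_\delta\theta-C_1^{-1}\big)D\Big).
\]
We choose $\theta$ so small that the last two terms are nonpositive. This
choice does not depend on $\eps$ or $s_0$. Then
$I(s)\le(s_0/s)^{\beta\theta}I(s_0)$, and (v) follows from \eqref{G}.
\end{proof}

For each $\eps$ we choose a sequence $s\to0$ along which $\omega(s)/\zeta$
converges weakly$^*$ in $L^\infty$, and we denote the limit by
$\omega(0)/\zeta$. By (ii),
\begin{equation}\label{omega0}
0\le\omega(0)\le C\omega(s),\qquad s\in(0,s_0].
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The linear regime}\label{sec:linear}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section $\Lambda$, $\zeta$, $\delta$, $\kappa$ and $s_0$ are fixed,
and $\eps\to0$. We denote by $C'$ any constant independent of $\eps$ and
$s$. By \eqref{energy} and Proposition \ref{pro:weight} (v),
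\begin{equation}\label{higher}
\int\omega(s)\,\rho_s^{1+\theta}\le C's^{-\beta\theta},\qquad s\in(0,s_0].
\end{equation}
Observe also that, both for $k=1$ and for $k=2$,
\begin{equation}\label{small}
\eps^{2-2\beta}/c\to0 .
\end{equation}

\begin{Lemma}[{\bf The nonlinear region is negligible}]\label{lem:nonlin}
We have $\displaystyle\int\omega(0)\,Ue\to0$.
\end{Lemma}
\begin{proof}
Assume $\eps^2\le s_0$, and let $s_i:=2^{-i}\eps^2$ for $i\ge1$, so that
$s_1=\eps^2/2$. Almost everywhere we have
$U=U_{s_1}-\int_0^{s_1}\Delta U_s\,ds$. By \eqref{p1} and \eqref{heat},
\[
U_{s_1}^2\le Cs_1\rho_{s_1}/c,\qquad |\Delta U_s|^2\le C\rho_s/(cs).
\]
Moreover $\rho_s\le C\rho_{s_i}$ for $s\in[s_i/2,s_i]$. Hence
$U\le C\sum_i(s_i\rho_{s_i}/c)^{1/2}$. Since $U\le1$ and $2\theta\le1$, we
get
\begin{equation}\label{chain}
U\le U^{2\theta}\le C\sum_{i\ge1}\big(s_i\rho_{s_i}/c\big)^\theta .
\end{equation}
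Fix $s\le s_0$ and let $F:=\omega(s)\rho_s^\theta$. By \eqref{ham} and
Proposition \ref{pro:weight} (ii),
\[
\log F(z+z')\ge\log F(z)+\theta\,v(z)\cdot z'-\frac{|z'|^2}{4s}-\frac{|z'|}{\sqrt s}.
\]
Jensen's inequality then gives $F\le C\,\Gamma_s*F$. Therefore, by
\eqref{omega0} and \eqref{higher},
\[
\int\omega(0)\,\rho\,\rho_s^\theta\le C\int\rho F
\le C\int\rho\ \Gamma_s*F=C\int\omega(s)\rho_s^{1+\theta}
\le C's^{-\beta\theta}.
\]
Together with \eqref{chain} this yields
\[
\int\omega(0)\,Ue\le C'\sum_{i\ge1}\big(s_i^{1-\beta}/c\big)^\theta
\le C'\big(\eps^{2-2\beta}/c\big)^\theta ,
\]
which tends to zero by \eqref{small}.
\end{proof}

\begin{Lemma}[{\bf The massless component}]\label{lem:massless}
Let $Z:=|da_s|+|\dv a_s|$. Then $\displaystyle\iint\omega Z^2\to0$.
\end{Lemma}
\begin{proof}
We may assume $k=2$, so that $\beta=3/4$. By \eqref{heat} and \eqref{p2},
\begin{equation}\label{Z1}
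Z^2\le C\rho_s/s,\qquad Z\le C\rho_s/\sqrt c .
\end{equation}
We claim that
\begin{equation}\label{Z2}
\int\zeta Z\le C'\sqrt c\ s^{-1/16},\qquad s\in(0,s_0].
\end{equation}
Let $J:=\frac12dj(\widetilde u)=d\widetilde u^1\wedge d\widetilde u^2$, so
that $|J|\le Ce/c$. By Theorem \ref{th:jac}, $J$ is bounded in the dual of
$C^{0,1/8}_c$ of a unit ball, uniformly with respect to $\eps$ and to the
center. Uniformity in the center holds because the theorem applies to any
sequence of translates of $\widetilde u$. If $|F|\le\zeta$, the $C^{0,1/8}$
norm of $F_s$ on the unit ball centered at $z$ is at most
$C'\zeta(z)s^{-1/16}$. By duality and a partition of unity we get
\[
\int\zeta\,|J_s|\le C's^{-1/16}.
\]
Now let $F$ be one of the forms $da-2\sqrt c\,J$ and $\dv a$. By \eqref{p2}
we have $\int\zeta|F_s|\le C'/\sqrt c$. By \eqref{p3}, $F$ is a combination
of first derivatives of functions bounded by $C\eps e/\sqrt c$, so that also
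$\int\zeta|F_s|\le C'\eps/\sqrt{cs}$. Interpolating and using
$\eps^{1/8}\le Cc$, we obtain
\[
\int\zeta\,|F_s|\le C'c^{-1/2}\eps^{1/8}s^{-1/16}\le C'\sqrt c\ s^{-1/16}.
\]
This proves \eqref{Z2}.

For fixed $s$, the function $Z$ is bounded uniformly in $\eps$ by the first
inequality in \eqref{Z1}. So $\int\omega(s)Z^2\to0$ by \eqref{Z2}. Moreover,
\eqref{Z1} gives
\[
Z^2\le Cc^{-1/2}s^{-7/8}Z\ \text{ where }\rho_s\le s^{-7/8},\qquad
Z^2\le Cs^{-1+7\theta/8}\rho_s^{1+\theta}\ \text{ elsewhere}.
\]
By \eqref{Z2} and \eqref{higher} it follows that
\[
\int\omega(s)Z^2\le C'\big(s^{-15/16}+s^{-1+\theta/8}\big).
\]
The right hand side is integrable on $(0,s_0)$, and we conclude by dominated
convergence.
\end{proof}

\begin{Lemma}[{\bf The massive component}]\label{lem:massive}
We have $\displaystyle\iint|r_s|\,\big(\omega|\Delta f_s|+|\nabla\omega|\,
|\nabla f_s|\big)\to0$.
\end{Lemma}
\begin{proof}
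Let $\lambda:=\min\{\sqrt s,\eps\}$. We have
$|\nabla f|^2+f^2/\eps^2\le C\rho$. Applying \eqref{heat} both to $f$ and to
$\nabla f$, we get
\[
|\nabla^2f_s|+\frac{|\nabla f_s|}{\sqrt s}\le C\,\frac{\lambda\sqrt{\rho_s}}{s},
\qquad
|r_s|\le|\Box f_s|+\frac{m^2|f_s|}{\eps^2}\le C\,\frac{\sqrt{\rho_s}}{\lambda}.
\]
Also $|r_s|\le C\rho_s/\sqrt c$ by \eqref{p2}. Since
$|\nabla\omega|\le\omega/\sqrt s$, the integrand is at most
\[
C\,\frac{\omega\rho_s}{s}\,\min\Big\{1,\lambda\sqrt{\rho_s/c}\Big\}
\le C\,\frac{\omega\rho_s^{1+\theta}}{s}\Big(\frac{\lambda^2}{c}\Big)^\theta .
\]
By \eqref{higher} the integral is bounded by
\[
C'c^{-\theta}\int_0^1\lambda^{2\theta}s^{-1-\beta\theta}\,ds
\le C'\big(\eps^{2-2\beta}/c\big)^\theta ,
\]
and we use \eqref{small}.
\end{proof}

We can now show that the oscillations seen by the weight have almost zero
lagrangian. Define
\begin{equation}\label{R}
R:=2\iint\omega\sum_{i=0}^NB(\partial_iY_s).
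\end{equation}
The integral converges by Proposition \ref{pro:weight} (iii), and
$R\in\cC$.

\begin{Proposition}[{\bf Weighted null form estimate}]\label{pro:null}
We have
\[
\limsup_{\eps\to0}|\ell(R)|\le C_\delta\,\kappa E,\qquad
\liminf_{\eps\to0}\Lambda(R)\ge-C_\delta\,\kappa E .
\]
\end{Proposition}
\begin{proof}
In this proof $a$, $f$, $r$, $Y$ stand for their heat extensions at $s$. The
index $i$ is summed from $0$ to $N$, and greek indices are raised with
$\eta$. By definition,
\[
\ell(R)=\iint\omega\Big(\partial_ia_\alpha\,\partial_ia^\alpha
+\partial_\alpha\partial_if\,\partial^\alpha\partial_if
+\frac{m^2}{\eps^2}\,\partial_if\,\partial_if\Big).
\]
Fix $s$. Replacing $\partial_ia_\alpha$ with $\partial_\alpha a_i$ in the
first term produces an error of at most $C\omega Z|\nabla Y|$. Two
integrations by parts then give
\[
\int\omega\,\partial_\alpha a_i\,\partial_ia^\alpha
=-\int\partial_\alpha\omega\ a_i\,\partial_ia^\alpha
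+\int\big(a_i\,\partial_i\omega+\omega\,\partial_ia_i\big)\dv a .
\]
For the other two terms we use
$\Box\partial_if-m^2\eps^{-2}\partial_if=\partial_ir$. Their integral equals
\[
-\int\partial_\alpha\omega\ \partial_if\,\partial^\alpha\partial_if
+\int r\,\big(\omega\Delta f+\nabla\omega\cdot\nabla f\big).
\]
Altogether,
\[
|\ell(R)|\le C\iint|\nabla\omega|\,|Y|\,|\nabla Y|
+C\iint\omega Z\,|\nabla Y|
+\iint|r|\,\big(\omega|\Delta f|+|\nabla\omega|\,|\nabla f|\big).
\]
The last two integrals tend to zero by Lemmas \ref{lem:massless} and
\ref{lem:massive} and Proposition \ref{pro:weight} (iii). Since
$|Y|^2\le C\rho_s$, parts (iii) and (iv) of the same proposition bound the
first integral by
\[
C\Big(\iint\rho_s\frac{|\nabla\omega|^2}{\omega}\Big)^{1/2}
\Big(\iint\omega|\nabla Y|^2\Big)^{1/2}\le C_\delta\,\kappa E .
\]
This proves the first assertion. If $\ell(R)\ge0$, then
$R+\ell(R)\,(2e^0\otimes e^0,0)\in\cR$. If $\ell(R)<0$, then
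$R+|\ell(R)|\,(0,1)\in\cR$. As $\Lambda\ge0$ on $\cR$, in both cases
$\Lambda(R)\ge-C|\ell(R)|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of the limit}\label{sec:structure}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{Theorem}[{\bf Structure theorem}]\label{th:structure}
The measure $X_*-X_\varphi$ takes values in $\cG_k$.
\end{Theorem}
\begin{proof}
Let $\Lambda$, $\zeta$, $\delta$, $\kappa$, $s_0$ be as in Section
\ref{sec:weight}. For fixed $\eps$ we have $X_s\to X$ in $L^1(\zeta\,dz)$
and $Y_s\to Y$ in $L^2(\zeta\,dz)$ as $s\to0$. Moreover $\sH X_s=0$ and
$\sH B(Y_s)=2\sum_iB(\partial_iY_s)$. Integrating \eqref{basic} in $s$ we
obtain
\begin{align*}
\int\zeta X_{s_0}&=\int\omega(0)X+\iint q\,\omega\,X_s,\\
\int\zeta B(Y_{s_0})&=\int\omega(0)B(Y)+\iint q\,\omega\,B(Y_s)-R .
\end{align*}
All integrals converge absolutely by Proposition \ref{pro:weight} (iii). We
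subtract these equalities and apply $\Lambda$:
\begin{equation}\label{key}
\begin{aligned}
\int\zeta\,\Lambda\big(X_{s_0}-B(Y_{s_0})\big)
={}&\int\omega(0)\,\Lambda\big(X-B(Y)\big)+\Lambda(R)\\
&+\iint q\,\omega\,\Lambda\big(X_s-B(Y_s)\big).
\end{aligned}
\end{equation}
The first term on the right tends to zero as $\eps\to0$, by \eqref{p1} and
Lemma \ref{lem:nonlin}. The second is estimated in Proposition
\ref{pro:null}. By Proposition \ref{pro:weight} (i) and (iii), the third is
at least $-C\delta\iint q\,\omega\rho_s\ge-C\delta E$.

On the left, $X_{s_0}$ and $Y_{s_0}$ are bounded uniformly in $\eps$, and
converge pointwise by Lemma \ref{lem:comp}. Hence
\[
\int\zeta\,\Lambda\Big((X_*)_{s_0}
-\big((d\varphi)_{s_0}\otimes(d\varphi)_{s_0},0\big)\Big)
\ge-C\delta E-C_\delta\,\kappa E .
\]
We let $s_0\to0$, then $\kappa\to0$, and finally $\delta\to0$. We get
\[
\int\zeta\,d\Lambda(X_*-X_\varphi)\ge0 .
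\]
Once normalized, the functions \eqref{zeta} form an approximate identity as
$L\to0$. Since $z_0$ is arbitrary, $\Lambda(X_*-X_\varphi)$ is a positive
measure. The closed convex cone $\cG_k$ is the intersection of countably
many half-spaces $\{\Lambda\ge0\}$, and the assertion follows.
\end{proof}

\subsection{The limit on the defect set}
We now compare $X_*$ with the area of the set $\Sigma$ of Lemma
\ref{lem:comp}. Let $X(z)=(S(z),w(z))$ be the density of $X_*$ with respect
to the Radon measure $\cH^h\rest\Sigma$, and let $\ell(z):=\ell(X(z))$. If
$k=1$ we set $c_0:=\int_{-1}^1\sqrt{2W(\xi)}\,d\xi$.

\begin{Lemma}[{\bf The defect set is timelike}]\label{lem:defect}
For $\cH^h$-almost every $z\in\Sigma$, case (b) of Lemma \ref{lem:ker} holds
for $X(z)$ with $\Pi=T_z\Sigma$. In particular $\Sigma$ is timelike.
Moreover
\[
2w\,\ell\ge c_0^2\lambda_\Sigma^2\quad\text{if }k=1,\qquad\qquad
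\ell\ge\pi\Theta\lambda_\Sigma\quad\text{if }k=2 .
\]
\end{Lemma}
\begin{proof}
At $\cH^h$-almost every $z\in\Sigma$, the $h$-dimensional blow-up of $X_*$
is $X(z)\,\cH^h\rest T_z\Sigma$ (see \cite[Chapter 2]{AFP}). The condition
$\dv T_*=0$ passes to the blow-up, and gives
$T(X(z))^\alpha_\beta\,\nu_\alpha=0$ for every conormal $\nu$. Since
$\eta T(X(z))$ is symmetric, the $k$-dimensional space
$\cN:=(T_z\Sigma)^\perp$ lies in the kernel of $T(X(z))$. So Lemma
\ref{lem:ker} applies.

Let $k=2$. Apply \eqref{product} to $\widetilde u$ and to the fields
$\psi b$, $\psi b'$, with $\psi\in C_c(\st)$ and $b,b'$ constant.
Differentiating with respect to $\cH^h\rest\Sigma$ we find that, at almost
every $z\in\Sigma$ and for all $b,b'$,
\begin{equation}\label{prod2}
\pi\Theta\,\big|\nu_1\wedge\nu_2\,(b,b')\big|\le\sqrt{S(b,b)\,S(b',b')} .
\end{equation}
In case (a) it follows that $\cN$ lies in the kernel of $\nu_1\wedge\nu_2$,
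which is $T_z\Sigma=\cN^\perp$. Then $\cN$ is a two-dimensional space of
null vectors, and this is impossible. So (b) holds. The lower bound follows
from \eqref{prod2} with $b=\n_1$, $b'=\n_2$, and from \eqref{area}.

Let $k=1$, and let $\Psi(u):=\int_0^u\sqrt{2W}$ on $[-1,1]$, extended by
constants outside. For the solutions we have
$|\partial_b\Psi(u)|^2\le2w\,S(b,b)$ pointwise. We test with a nonnegative
function, use the Cauchy-Schwarz inequality, let $\eps\to0$ and
differentiate. We obtain, at almost every $z\in\Sigma$ and for all $b$,
\begin{equation}\label{prod1}
c_0^2\,\nu_1(b)^2\le2w\,S(b,b).
\end{equation}
Suppose that (a) holds. Taking $b=\n:=\eta^{-1}\nu_1$ we see that $\n$ is
null. No timelike vector is orthogonal to $\n$, so $\tr_\eta S\ge0$ by Lemma
\ref{lem:aver}. As $\ell=0$, this forces $w=0$, which contradicts
\eqref{prod1}. So (b) holds, and we conclude by taking $b=\n_1$ in
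\eqref{prod1}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convergence to stationary varifolds}\label{sec:conv}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We are ready to prove the main results. Their only hypotheses are
\eqref{pot} and the energy bound \eqref{energy}. The limit objects are those
of Lemma \ref{lem:comp}.

\begin{Theorem}[{\bf Complex valued solutions}]\label{th:k2}
Let $k=2$ and $N\ge2$. Then $\Sigma$ is timelike, and there exists a
stationary varifold $V\in\LV_{N-1}$ such that
\[
T_*=T_\varphi+T_V,\qquad V\ge\pi\,V(\Sigma,\Theta).
\]
More precisely, $V=V_1+V_2$ with $V_1,V_2\in\LV_{N-1}$, where
\[
V_1\ge\pi\,V(\Sigma,\Theta),\qquad
\sigma_{V_1}=\ell_*-\tfrac12(d\varphi,d\varphi),
\]
and $T_{V_2}$ is also the tensor of a lorentzian $1$-varifold with area
$2w_*$.
\end{Theorem}
\begin{proof}
Consider the measure
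\[
X':=X_*-X_\varphi-\pi\Theta\,X_{T_z\Sigma}\ \sigma^h\rest\Sigma .
\]
Outside $\Sigma$ it takes values in $\cG_2$ by Theorem \ref{th:structure}.
The measure $X_\varphi$ vanishes on $\Sigma$. By Lemma \ref{lem:defect}, the
density of $X'$ with respect to $\cH^h\rest\Sigma$ is
\[
(\ell-\pi\Theta\lambda_\Sigma)\,X_{T_z\Sigma}+(S',w),
\]
where the coefficient is nonnegative and $(S',w)\in\cR$. So $X'$ is a Radon
measure with values in $\cG_2$. By Lemma \ref{lem:sel} it is represented by
a positive measure $\mathfrak m$ on $\st\times\cZ_2$.

The map $T$ sends $\cZ_2\setminus\cR$ into $B_{N-1}$. Let $V_1$ be the sum
of $\pi V(\Sigma,\Theta)$ and of the image under this map of
$\mathfrak m\rest\big(\st\times(\cZ_2\setminus\cR)\big)$. The remaining part
of $\mathfrak m$ represents a measure $X''$ with values in $\cR$. By Lemma
\ref{lem:aver} (ii), $T(X'')$ is the tensor of a $1$-varifold, and also of a
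varifold $V_2\in\LV_{N-1}$. Then $V:=V_1+V_2$ satisfies
$T_V=T_*-T_\varphi$. Both $T_*$ and $T_\varphi$ are divergence free, so $V$
is stationary.

Finally, $\ell(X_\Pi)=1=\tr P_\Pi/h$, and $\ell$ vanishes on $\cR$. This
gives the formula for $\sigma_{V_1}$. The second components of $X_\varphi$
and of $X_\Pi$ are zero, and $\tr T=2w$ on $\cR$. Hence
$\tr T(X'')=2w_*$.
\end{proof}

\begin{Remark}[{\bf Energy of the vortices}]
Theorem \ref{th:k2} gives
\begin{equation}\label{enineq}
e_*\ge\tfrac12|\nabla\varphi|^2+\pi\Theta\,(P_{T_z\Sigma})^0_0\ \sigma^h\rest\Sigma .
\end{equation}
The last term is the relativistic energy of $\pi V(\Sigma,\Theta)$. Thus the
bound on the initial energy controls the relativistic energy of the vortices
after any number of collisions. In an open set where \eqref{enineq} is an
equality we have $V=\pi V(\Sigma,\Theta)$. In such a set the vortices form
by themselves a stationary integer rectifiable varifold.
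\end{Remark}

\begin{Theorem}[{\bf Scalar solutions}]\label{th:k1}
Let $k=1$. Then $\Sigma$ is timelike, and the following assertions hold.
\begin{itemize}
\item[(i)] If $N\le2$, there exists a stationary varifold $V\in\LV_N$ such
that
\[
T_*=T_V,\qquad V\ge c_0\,V(\Sigma,1).
\]
\item[(ii)] If $N\ge3$, there exist $V\in\LV_N$ and $V'\in\LV_{N-1}$ such
that
\[
T_*=T_V+T_{V'},\qquad \sigma_{V'}=(\ell_*-2w_*)^+ .
\]
If $\ell_*\le2w_*$, one can take $V'=0$, and $V$ is stationary.
\end{itemize}
\end{Theorem}
\begin{proof}
(i) If $N\le2$, a timelike plane of codimension two is a line or does not
exist. So $T(\cG_1)\subseteq K_N$ by Lemma \ref{lem:aver} (ii), and $T_*$
takes values in $K_N$ by Theorem \ref{th:structure}. We claim that also
$T_*-c_0P_{T_z\Sigma}\,\sigma^N\rest\Sigma$ does. The conclusion then
follows from Lemma \ref{lem:sel} and $\dv T_*=0$.

At almost every $z\in\Sigma$, Lemma \ref{lem:defect} gives
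$T(X(z))=\ell P_\Pi-\eta^{-1}S'$ with $\Pi=T_z\Sigma$. If $N=1$, then
$\ell-2w=\tr_\eta S'\le0$ and $T(X(z))=2wP_\Pi$. The claim holds because
$2w\ge\sqrt{2w\ell}\ge c_0\lambda_\Sigma$. If $N=2$, let $b_+,b_-$ be a basis
of $\Pi$ made of null vectors. Then $S'$ is a linear combination of
$b_+^\flat\otimes b_+^\flat$, $b_-^\flat\otimes b_-^\flat$ and $\eta P_\Pi$,
and the first two coefficients $\alpha_\pm$ are nonnegative since $S'\ge0$.
Computing the trace we find
\[
T(X(z))=\Big(\frac\ell2+w\Big)P_\Pi-\sum_\pm\alpha_\pm\,b_\pm\otimes b_\pm^\flat .
\]
The claim holds because $\ell/2+w\ge\sqrt{2w\ell}\ge c_0\lambda_\Sigma$.

(ii) By Theorem \ref{th:structure} and Lemma \ref{lem:sel}, the density of
$X_*$ with respect to $e_*$ is a sum $X_1+X_2+X_3$ of Borel functions. Here
$X_p$, for $p=1,2$, is a superposition of elements $X_\Pi$ with $\Pi$ of
codimension $p$, and $X_3=(S_3,w_3)\in\cR$. Set $\xi_2:=\ell(X_2)$,
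$\xi_3:=2w_3$ and $\xi:=\min\{\xi_2,\xi_3\}$. The density of $\ell_*-2w_*$
is $\xi_2-\xi_3$.

Where $\xi>0$, the element $(\xi/\xi_2)X_2+(\xi/\xi_3)X_3$ of $\cC$
satisfies $\ell=2w=\xi$. By Lemma \ref{lem:aver} (i) we can transfer it into
$X_1$. After this change $\ell(X_2)=(\xi_2-\xi_3)^+$. Let $V'$ be the
$(N-1)$-varifold given by the planes forming $X_2$, so that
$\sigma_{V'}=(\ell_*-2w_*)^+$. It has no null part, hence it vanishes if its
area does. By Lemma \ref{lem:aver} (ii), $T_*-T_{V'}$ takes values in $K_N$,
and therefore equals $T_V$ for some $V\in\LV_N$.
\end{proof}

The measure $\ell_*-2w_*$ is the limit of
$\frac\eps2(du,du)-\frac1\eps W(u)$, the lorentzian analog of the
discrepancy. In the parabolic case its sign is obtained from the maximum
principle \cite{Il}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:ex}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
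In this section $W(u)=\frac14(1-|u|^2)^2$.

\begin{Example}[{\bf A free phase}]
Let $k=2$, and identify $\R^2$ with $\mathbb C$. The maps
\[
u=\sqrt{1+\eps^2|\log\eps|}\ \exp\big(it\sqrt{|\log\eps|}\big)
\]
are solutions with bounded energy. We have $\varphi=t$ and
$T_*=T_\varphi=\frac12\diag(1,-1,\dots,-1)$. This matrix has negative trace,
so it is not the tensor of a varifold. Hence $T_\varphi$ cannot be omitted
in Theorem \ref{th:k2}.
\end{Example}

\begin{Example}[{\bf Diffuse radiation}]
Let $k\in\{1,2\}$. Let $u=u(t)$ be the real solution with $u(0)=1$ and
$u'(0)=\sqrt{2/c}$, so that $e\equiv1$. It oscillates around $1$ with
amplitude $O(\eps/\sqrt c)$ and period $O(\eps)$. The oscillation is
asymptotically harmonic, so that $X_*=(e^0\otimes e^0,\frac12)$ and
\[
T_*=\diag(1,0,\dots,0),\qquad \ell_*=0,\qquad \varphi=0,\qquad \Sigma=\emptyset .
\]
The energy of $V$ is the Lebesgue measure, hence $V$ is not weakly
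rectifiable in the sense of \cite{BNO2}. The assumptions of \cite{BNO1} fail
as well, since $\ell_*=0$. Cutting off the initial velocity in space we get
solutions of finite total energy with the same limit inside a cone. Thus the
weakly rectifiable class is too small to contain all the limits of HGL.
\end{Example}

\begin{Example}[{\bf Ripples}]
This example is taken from \cite{Neu,Je}. Let $k=1$ and $N=2$, and consider
the exact solutions
\[
u=\tanh\Big(\frac{x^2-\sqrt\eps\,\sin\big((x^1-t)/\sqrt\eps\big)}{\sqrt2\,\eps}\Big).
\]
Then $\Sigma$ is the plane $\Pi=\{x^2=0\}$ and, with $b:=e_0+e_1$,
\[
T_*=c_0\Big(P_\Pi-\frac12\,b\otimes b^\flat\Big)\,\cH^2\rest\Pi .
\]
So the inequality $V\ge c_0V(\Sigma,1)$ can be strict even when all the
energy concentrates on a smooth minimal surface.
\end{Example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix: jacobians and measurable selections}\label{sec:app}
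%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The first part of the following theorem is due to Jerrard and Soner
\cite{JS} (see also \cite{ABO}). Inequality \eqref{product} is the product
estimate of Sandier and Serfaty \cite[Theorem 1]{SS}. No equation is
assumed.

\begin{Theorem}[{\bf Jacobians}]\label{th:jac}
Let $\Omega$ be a ball in $\R^d$, $d\ge3$, and let
$v_\eps\in H^1(\Omega;\R^2)$, $\eps\to0^+$, be a sequence such that
\[
\int_\Omega|\nabla v_\eps|^2+\frac{(1-|v_\eps|^2)^2}{\eps^2}=O(|\log\eps|).
\]
Then the forms $J_\eps:=dv_\eps^1\wedge dv_\eps^2$ are precompact in the
dual of $C^{0,\gamma}_c(\Omega)$ for every $\gamma\in(0,1]$. Every limit has
the form $\pi J_*$, where
\[
J_*=\Theta\,\nu_1\wedge\nu_2\ \cH^{d-2}\rest\Sigma ,
\]
$\Sigma$ is $(d-2)$-rectifiable with euclidean orthonormal conormals
$\nu_1,\nu_2$, and $\Theta$ is integrable with positive integer values. If
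$J_\eps\to\pi J_*$, then for all $b,b'\in C_c(\Omega;\R^d)$
\begin{equation}\label{product}
\pi\,\Big|\int_\Omega J_*(b,b')\Big|\le\liminf_{\eps\to0}\frac1{|\log\eps|}\,
\|\partial_bv_\eps\|_{L^2}\,\|\partial_{b'}v_\eps\|_{L^2}.
\end{equation}
\end{Theorem}

\begin{Lemma}[{\bf Representation of cone valued measures}]\label{lem:sel}
Let $\cZ$ be a compact subset of a finite dimensional vector space, on which
some linear functional $e$ equals $1$. Let $\mu$ be a Radon measure on $\st$
with values in the convex cone generated by $\cZ$. Then there is a positive
Radon measure $\mathfrak m$ on $\st\times\cZ$ such that
$\mu(F)=\int_{F\times\cZ}\xi\,d\mathfrak m(z,\xi)$ for every bounded Borel
set $F$.
\end{Lemma}
\begin{proof}
The density $\bar\xi(z)$ of $\mu$ with respect to the positive measure
$e(\mu)$ lies in the convex hull of $\cZ$. The barycenter map from the
probability measures on $\cZ$ onto this hull is a continuous surjection
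between compact metric spaces. Hence it has a Borel right inverse
$\xi\mapsto\mathfrak p_\xi$ \cite[Chapter I]{Pa}. We take
$\mathfrak m:=e(\mu)\otimes\mathfrak p_{\bar\xi(z)}$.
\end{proof}

\end{document}
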